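\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}
\def\<{\langle}
\def\>{\rangle}
\def\Sg{\mathit{\Sigma}}
\def\itPi{\mathit{\Pi}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\sk{\mathsf{k}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ext}{Ext}
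\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}

\title{On Beilinson's conjecture for odd symmetric power $L$-functions of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of Beilinson's conjecture at every simple trivial zero of the symmetric $n$-th power $L$-function, for all odd $n\geq3$ and all non-CM elliptic newforms of even weight at least $10$ and trivial character. We realize the symmetric power in the cohomology of an orthogonal Shimura variety and construct extensions of Nori motives. Up to algebraic factors, their regulators are the non-critical $L$-values divided by Deligne's explicit periods. The result follows from a regulator formula for the standard $L$-functions of $\SO(2d-1,2)$, valid for every $d\geq2$ and free of non-vanishing hypotheses.
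\end{abstract}

\maketitle

\section{Introduction}

Deligne's conjecture \cite{Del} expresses the critical values of a motivic $L$-function in terms of periods. Beilinson \cite{Bei} extended it to the other integers, where the period must be multiplied by a regulator. For the symmetric power $L$-functions $L(s,\Sym^n f)$ of a newform $f$, the critical values are now well understood. After the work of Shimura, Sturm, Garrett--Harris, and Morimoto for small $n$, Chen treated $n=6$ by means of the coherent cohomology of Hilbert--Siegel varieties \cite{Chen6}, and later every $n$ for elliptic newforms of weight at least $5$ \cite{Chen}.

Much less is known at the non-critical integers. The regulator formula for $n=1$ goes back to Beilinson and Scholl (see \cite{DS}). The formulas of Beilinson \cite{Bei} and Brunault--Chida \cite{BC} for Rankin--Selberg products bear on $n=2$. Lemma \cite{Lem} studied Siegel threefolds, whose cohomology contains the case $n=3$. There are related results for Picard modular surfaces \cite{PS} and for $\GSp_6$ \cite{BCLR}. All of these start from Siegel units or Eisenstein symbols and concern $L$-functions of small degree. In this paper we treat all odd $n\geq3$, at all the integers where the regulator is expected to have rank one.

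\subsection{Main result}\label{SS:main}

Let $f$ be a non-CM elliptic newform of even weight $\kappa$ and trivial character, and let $M_f$ be its motive. Let $n=2r-1\geq3$ and $w=n(\kappa-1)$. The rightmost critical point of $L(s,\Sym^nf)$ is $r(\kappa-1)$. The trivial zeros of order one are the points $w+1-j$, where $j$ is an integer with
\begin{equation}\label{E:range}
r(\kappa-1)<j\leq(r+1)(\kappa-1).
\end{equation}
Let $c^\pm(f)$ be Deligne's periods of $M_f$. By \cite[Proposition 7.7]{Del}, those of $\Sym^nM_f$ are
\[
c^\pm(\Sym^nf)=(2\pi i)^{(1-\kappa)r(r-1)/2}\cdot c^\pm(f)^{r(r+1)/2}\cdot c^\mp(f)^{r(r-1)/2}.
\]

By a motive we mean a mixed Nori motive over $\Q$ with coefficients in $\Qb\subset\C$ (see \cite{HM}). Let $M$ be pure. Suppose that its only Hodge types with both entries less than $j$ are $(p,q)$ and $(q,p)$, where $p>q$. Given an extension
\[
\xi:\quad 0\longrightarrow M\longrightarrow X\longrightarrow\Qb(-j)\longrightarrow0,
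\]
lift the de Rham generator of $\Qb(-j)$ to $x_1\in F^jX_\C$ and to $x_2\in\overline F{}^jX_\C$. The component of $x_1-x_2\in M_\C$ of type $(p,q)$ does not depend on the lifts. We denote it by
\[
\reg(\xi)\in\gr_F^pM_{\rm dR}\otimes_{\Qb}\C.
\]

Take $M=\Sym^nM_f$, $j$ as in (\ref{E:range}), and $\pm=(-1)^j$. Then $p=r(\kappa-1)$. Deligne cohomology is the cokernel of the period map from $M_B^\pm(j)$ to $M_{\rm dR}/F^j$, and the period map to $M_{\rm dR}/F^p$ is an isomorphism of determinant $(2\pi i)^{rj}c^\pm(\Sym^nf)$. So the cokernel is the line $\gr_F^p$, and $\reg$ is the Beilinson regulator up to a rational factor. Modulo $\Qb^\times$, the existence part of Beilinson's conjecture therefore reads as follows.

\begin{conj}[Beilinson]\label{C:B}
Let $M=\Sym^nM_f$, let $j$ satisfy (\ref{E:range}), and put $\pm=(-1)^j$. There exist $\xi\in\Ext^1(\Qb(-j),M)$ and a basis $\delta$ of the $\Qb$-line $\gr_F^{r(\kappa-1)}M_{\rm dR}$ such that
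\begin{equation}\label{E:B}
\reg(\xi)=\frac{L(j,\Sym^nf)}{(2\pi i)^{rj}\cdot c^\pm(\Sym^nf)}\cdot\delta.
\end{equation}
\end{conj}

We prove this formula for the realization of the symmetric power in a Shimura variety.

\begin{thm}\label{T:main}
Assume $\kappa\geq10$, and let $n\geq3$ be odd. There is a pure motive $M$ of rank $n+1$, a Tate twist of a direct summand of the cohomology of an orthogonal Shimura variety, with the following properties.
\begin{itemize}
\item[(1)] $M$ has the same Hodge numbers and the same $\ell$-adic realizations as $\Sym^nM_f$.
\item[(2)] For every $j$ satisfying (\ref{E:range}), formula (\ref{E:B}) holds for some $\xi\in\Ext^1(\Qb(-j),M)$ and some basis $\delta$ of $\gr_F^{r(\kappa-1)}M_{\rm dR}$. In particular, $\xi$ does not split.
\end{itemize}
\end{thm}

This has a consequence toward the conjecture of Kontsevich and Zagier \cite{KZ}.

\begin{cor}\label{C:periods}
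For $f$, $n$, and $j$ as in Theorem \ref{T:main}, the numbers $L(j,\Sym^nf)$ and $L'(w+1-j,\Sym^nf)$ are quotients of periods.
\end{cor}

\begin{rmk}
Theorem \ref{T:main} falls short of Beilinson's full conjecture in the following respects. The Tate conjecture predicts that $M\simeq\Sym^nM_f$, which would give Conjecture \ref{C:B} as stated. We prove neither this isomorphism nor the equality of Deligne's periods of the two motives. Our classes are extensions of motives, and we do not lift them to $K$-theory. We do not discuss their integrality or bound the group $\Ext^1$ from above. Finally, as in \cite{Chen6}, we use Arthur's classification \cite{Art}. We also use its extensions \cite{CZ}, \cite{Shin}, \cite{Tai}, and so we share the dependence of these works on the twisted weighted fundamental lemma.
\end{rmk}

\subsection{An outline of the proof}

The main step is Theorem \ref{T:general}. It concerns a cuspidal representation $\Sg$ of a special orthogonal group $G$ of signature $(2d-1,2)$, and expresses the ratio of a non-critical value to a critical value of $L(s,\Sg)$ as a regulator. In \S\,\ref{S:proof} we deduce Theorem \ref{T:main} from it and from the theorems of Newton--Thorne and Chen.

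To prove Theorem \ref{T:general}, we embed $G$ in a group $G'$ of signature $(2d,2)$. The zero-dimensional cusps for $G'$ involve a group $H$ of signature $(2d-1,1)$. A single cohomology class $\eta$ on a hyperbolic manifold for $H$ produces an Eisenstein class on $G'$ for each integer $s$ in a certain range.
\begin{itemize}
\item[(1)] If $s+\frac12$ is non-critical, the restriction of this class to $G$ is an extension of motives.
\item[(2)] If $s+\frac12$ is critical, the restriction is a rational class in coherent cohomology.
\end{itemize}
In both cases the pairing with a harmonic form $\omega$ in $\Sg$ unfolds to a quotient of $L$-values times a period of $\omega$ against $\eta$. In \S\,\ref{S:regulator} we show by Stokes' theorem that the two periods agree up to an algebraic factor. They cancel in the ratio, so no archimedean integral has to be evaluated. In \S\,\ref{S:nonvanishing} we find $\eta$ for which the period is non-zero.

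The construction of mixed motives from Eisenstein cohomology is due to Harder \cite{Hd}. Pullbacks of Eisenstein classes are used in a similar way by Sangiovanni Vincentelli and Skinner in their work on Euler systems. The period that cancels is analogous to the occult period of Harris \cite{H3}. The non-vanishing argument borrows ideas of Harris--Li \cite{HL} and Burger--Sarnak \cite{BS}.

\subsection{Notation}

We write $x\sim y$ if $x\in\Qb^\times y$. Let $\A$ be the ring of adeles of $\Q$ and $\A_f$ its finite part. For a group $G$ over $\Q$, let $G^+$ be the identity component of $G(\R)$, let $G(\Q)^+=G(\Q)\cap G^+$, and let $\mathfrak g$ be the complexified Lie algebra. Automorphic $L$-functions have center $\frac12$, and induction is normalized unless we say otherwise. We label algebraic representations by their infinitesimal characters. The Cartan component of a tensor product of two irreducible representations is the constituent whose highest weight is the sum of the two highest weights.

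\section{Motives of orthogonal Shimura varieties}

Let $d\geq2$ and $m=2d-1$. Let $V$ be a quadratic space over $\Q$ of signature $(m,2)$, and let $G=\SO(V)$. Let $\check D$ be the quadric of isotropic lines in $V_\C$, and let $D\subset\check D$ be the hermitian domain of $G^+$. For a neat level $K$, the Shimura variety $\Sh_K$ is defined over $\Q$ and has complex points $G(\Q)^+\backslash D\times G(\A_f)/K$. We fix $b=(b_1,\dots,b_d)\in(\frac12+\Z)^d$ such that
\begin{equation}\label{E:b}
b_i-b_{i+1}\geq3\quad(1\leq i<d),\qquad b_d\geq\tfrac92 .
\end{equation}
Let $E_b$ be the algebraic representation of $G$ with infinitesimal character $b$.

\subsection{Cohomology and differential forms}\label{SS:forms}

The facts recalled here hold for orthogonal Shimura varieties of either parity. An algebraic representation $E$ defines a variation of Hodge structure of weight zero. By the Kuga--Satake construction, it is a summand of a sum of twisted direct images of powers of an abelian scheme over a finite cover of $\Sh_K$. The projectors, and all maps induced by maps of representations, are fiberwise Hodge classes on abelian varieties, and hence are motivated \cite{And}. By the fundamental exact sequence for motivic local systems \cite{JT} they are morphisms of Nori motivic sheaves. They are defined over $\Q$, as their $\ell$-adic realizations are. Thus $H^i(\Sh_K,E)$ is a motive. Hecke operators and pullbacks come from maps of complexes of motives, so their cones also have motivic cohomology groups \cite{IM}, \cite{Tub}.

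Let $\mathcal A^\bullet(\Sh_K,E)$ be the complex of smooth $E$-valued forms that are slowly increasing together with all their derivatives. Adding the type of a form to the Hodge type of its coefficient gives a pointwise bigrading, and hence filtrations $F$ and $\overline F$. The complex computes $H^\bullet(\Sh_K,E)$ with its two Hodge filtrations, and its differential is strict for each. Its graded pieces for $F$ compute the coherent cohomology of canonical extensions. Poincar\'e and Serre duality against cusp forms are given by integration. See \cite{H2} and \cite{HZ}. These identifications are induced by maps of resolutions, so they apply to cones as well.

\subsection{The dual BGG complex}\label{SS:BGG}

The algebraic de Rham complex $\Omega^\bullet\otimes E$ on the compact dual has the dual BGG complex $\cB^\bullet$ as a direct summand \cite{Fal}, \cite{CD}. More precisely, there are filtered equivariant differential operators $\iota$, $\pr$, $h$ defined over $\Qb$, of which the first two are maps of complexes, such that
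\begin{equation}\label{E:homotopy}
\pr\circ\,\iota=1,\qquad 1-\iota\circ\pr=dh+hd .
\end{equation}
Each $\cB^i$ is a sum of irreducible homogeneous bundles given by Kostant's theorem, and each summand lies in a single filtration degree. For $E=E_b$, the bundle $\cB^i$ is irreducible of degree
\[
p_i=\tfrac m2-b_{i+1}\quad(0\leq i<d),\qquad p_i=\tfrac m2+b_{2d-i}\quad(d\leq i\leq m).
\]
The fiber $U$ of $\cB^d$ is the representation of $\SO(m)$ with infinitesimal character $(b_1,\dots,b_{d-1})$, and
\[
\gr_F^{p_d}H^m(\Sh_K,E_b)=H^{d-1}((\cB^d)^{\rm can}).
\]

\subsection{Discrete series representations}

The group $G(\R)$ has $d$ discrete series representations with infinitesimal character $b$. The $i$-th has $b_i$ as the $\SO(2)$-entry of its Harish-Chandra parameter, and it contributes the Hodge types $(\frac m2\pm b_i,\frac m2\mp b_i)$ in degree $m$. Let $\Sg_b$ be the one with $i=d$. It is self-dual, and it is the sum of two representations of $G^+$. Let $\Sg_b^+$ be the summand that gives harmonic forms of type $(p_{d-1},p_d)$. Such a form pairs with $\cB^d$-valued $(0,d-1)$-forms through the Cartan component of $\bigwedge^{d-1}\C^m\otimes U$, which is the lowest $K$-type of $\Sg_b^+$.

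For $g\in G(\R)$ with Cartan coordinates $t_1\geq t_2\geq0$, put $\Delta(g)=\cosh t_1\cosh t_2$. This is the absolute value of the determinant of the compression of $g$ to the base negative plane.

\begin{lemma}\label{L:exponents}
\leavevmode
\begin{itemize}
\item[(1)] Let $\mathfrak n$ be the nilradical of the stabilizer of a real isotropic line. Let $X_0$ be the central element of a Levi subalgebra that acts on $\mathfrak n$ by $1$. On the $\mathfrak n$-coinvariants of the Harish-Chandra module of $\Sg_b$, the operator $X_0$ is killed by a polynomial whose roots are among the numbers $\frac m2+b_i$.
\item[(2)] The matrix coefficient of $\Sg_b$ formed from a smooth vector and a $K$-finite vector is $O(\Delta^{-d-1/4})$, continuously in the smooth vector.
\end{itemize}
\end{lemma}

\begin{proof}
Write an exponent along the minimal parabolic subgroup as $(d-\frac12+e_1,d-\frac32+e_2)$. By the Casselman--Osborne lemma, $|e_1|$ and $|e_2|$ are distinct entries of $b$. Square-integrability gives $e_1>0$ and $e_1+e_2>0$. The $\mathfrak n$-coinvariants have finite length under the Levi subgroup, so (1) follows. By (\ref{E:b}) we have $e_1\geq\frac32$ and $e_1+e_2\geq3$. The exponent is therefore at least $(d+\frac12)(t_1+t_2)$ on the positive chamber, and (2) follows from \cite[Theorem 4.3.5]{Wal}.
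\end{proof}

\subsection{The motive of a cuspidal representation}\label{SS:motive}

Let $\Sg$ be a cuspidal automorphic representation of $G(\A)$ such that $\Sg_\infty=\Sg_b$ and $\Sg_p$ is tempered for almost all $p$. Its finite part $\Sg_f$ is defined over $\Qb$, and it is self-dual because $\dim V$ is odd. Put
\[
M(\Sg_f)=\Hom_{G(\A_f)}\bigl(\Sg_f,\varinjlim_KH^m(\Sh_K,E_b)\bigr).
\]
The Hecke eigenvalues of $\Sg$ do not occur in Eisenstein cohomology. Indeed, the inducing data there have a non-zero real exponent $b_i$ or $(b_i\pm b_j)/2$, so their Satake parameters are not tempered \cite{Fra}. Since $E_b$ has regular highest weight, cuspidal cohomology is concentrated in degree $m$. Hence $M(\Sg_f)$ is pure of weight $m$. Moreover, for each $K$ there is a Hecke operator $T$ over $\Qb$ which projects $H^m(\Sh_K,E_b)$ onto $M(\Sg_f)\otimes\Sg_f^K$ and kills the other cohomology groups.

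By a \emph{test form} we mean a harmonic cusp form $\omega$ of type $(p_{d-1},p_d)$ in the $\Sg_f$-isotypic part. We fix an invariant pairing on $E_b$ and write $\<x,\omega\>=\int_{\Sh_K}x\wedge\omega$. The test forms of level $K$ are dual to $\gr_F^{p_d}M(\Sg_f)_\C\otimes\Sg_f^K$, and they are fixed by the transpose of $T$. Since $p_{d-1}+p_d=m$, an $m$-form $x$ satisfies
\begin{equation}\label{E:type}
x\wedge\omega=0\qquad\text{if }x\in F^{p_d+1}+\overline F{}^{\,p_{d-1}+1}.
\end{equation}

\section{Proof of main result}\label{S:proof}

\subsection{The regulator formula for odd orthogonal groups}

The rightmost critical point of the standard $L$-function of $\Sg$ is $b_d$.

\begin{thm}\label{T:general}
Let $\Sg$ be as in \S\,\ref{SS:motive}. Let $s$ be an integer with $b_d<s<b_{d-1}$, and let $s'\in\{b_d-\frac12,b_d-\frac32\}$ have the parity of $s$. There exist $\xi\in\Ext^1(\Qb(-d-s),M(\Sg_f))$ and a non-zero $\delta\in\gr_F^{p_d}M(\Sg_f)_{\rm dR}$ such that
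\[
\reg(\xi)=\frac{L^S(s+\frac12,\Sg)}{(2\pi i)^{d(s-s')}\cdot L^S(s'+\frac12,\Sg)}\cdot\delta .
\]
Here $S$ is a sufficiently large finite set of places.
\end{thm}

The proof occupies \S\,\ref{S:regulator} and \S\,\ref{S:nonvanishing}.

\begin{rmk}
Suppose that $M(\Sg_f)$ has rank $2d$ and that its $L$-function is that of $\Sg$. By the discussion in \S\,\ref{SS:main}, the class $\xi$ satisfies Beilinson's formula for $M(\Sg_f)$ if and only if Deligne's conjecture holds for $M(\Sg_f)$ at $s'+\frac12$, both modulo $\Qb^\times$.
\end{rmk}

\subsection{Descent of symmetric powers}

By Newton and Thorne \cite{NT}, $\Sym^nf$ defines a unitary cuspidal representation $\itPi$ of $\GL_{2r}(\A)$. It is symplectic, and the positive entries of its infinitesimal character are $(2i-1)(\kappa-1)/2$ for $1\leq i\leq r$. In general $\itPi$ does not descend to a group of signature $(2r-1,2)$, so we add auxiliary summands.

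\begin{prop}\label{P:descent}
Assume $\kappa\geq10$. There exist $d\in\{r,r+1,r+2\}$, a group $G$, and $\Sg$ as in \S\,\ref{SS:motive} with the following properties.
\begin{itemize}
\item[(1)] The parameter of $\Sg$ is $\itPi\boxplus g_1\boxplus\dots\boxplus g_{d-r}$, where the $g_i$ are newforms of trivial character.
\item[(2)] We have $b_d=(\kappa-1)/2$ and $b_{d-1}=3(\kappa-1)/2$, and (\ref{E:b}) holds.
\item[(3)] The motive $M=M(\Sg_f)(\frac{m-w}2)$ satisfies Theorem \ref{T:main}-(1).
\end{itemize}
\end{prop}

\begin{proof}
Let $d\geq r$ be the least integer congruent to $1$ or $2$ modulo $4$. The Kottwitz sign of $\SO(2d-1,2)$ is then $+1$, so we can take $G$ split at all finite places. We use Ta\"ibi's multiplicity formula \cite{Tai}. For a generic parameter, a member of the global packet occurs, with multiplicity one, exactly when the product of its local signs on each summand of the parameter is $1$.

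At infinity there is one sign for each entry of $b$. By \cite[\S\,12]{GP}, the signs of the $i$-th discrete series are obtained from a fixed alternating sequence by changing its $i$-th term. Their product is the Kottwitz sign $+1$.

If $d=r$, we take $\Sg_p$ generic for all $p$. Suppose $d>r$, so that $r\geq3$ and $d\geq5$. Fix a prime $q$ not dividing the level of $f$. The largest entry of $\itPi$ is $w/2$. Choose a newform $g_1$ of level $q$ with entry $w/2+3$ or $w/2-3$. If $d=r+2$, choose also a newform $g_2$ of level $q$ with entry $w/2+6$. The two choices for $g_1$ put $w/2$ in adjacent positions, neither of which is the last. So for one of them, $\Sg_b$ has sign $+1$ on $\itPi$. It then has the same sign $\varepsilon$ on each $g_i$, and $\varepsilon^{d-r}=1$. The $g_i$ are twists of the Steinberg representation at $q$, so the packet of the split group $G(\Q_q)$ has a member $\Sg_q$ with sign $\varepsilon$ on each $g_i$. Take $\Sg_p$ generic for $p\neq q$.

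In both cases $\Sg$ is discrete automorphic. It is cuspidal because $\Sg_b$ is tempered, and it satisfies (1) and (2). If we replace $\Sg_b$ by the $i$-th discrete series, the signs change at the entries $i$ and $d$. The result is automorphic exactly when $b_i$ is an entry of $\itPi$. This gives the rank and the Hodge numbers of $M$. By \cite[Chapter 9]{Zhu}, the semisimplified $\ell$-adic realization is the Galois representation attached to one summand of the parameter. Its rank is $2r\geq4$, so that summand is $\itPi$, whose Galois representation is irreducible.
\end{proof}

\subsection{Proof of Theorem \ref{T:main} and Corollary \ref{C:periods}}

Take $\Sg$ and $M$ from Proposition \ref{P:descent}, and put $s=j-\frac{w+1}2$. Then (\ref{E:range}) says that $b_d<s<b_{d-1}$. Let $s'$ be as in Theorem \ref{T:general}, and put $j'=s'+\frac{w+1}2$. Then $j'\equiv j\pmod2$, and $j'$ is a critical point in the region of absolute convergence. Chen's theorem \cite[Theorem A]{Chen}, which is Deligne's conjecture for all symmetric powers in weight at least $5$, gives
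\[
L(j',\Sym^nf)\sim(2\pi i)^{rj'}c^\pm(\Sym^nf).
\]
The entries of the $g_i$ exceed $b_{d-1}$. So $s+\frac12$ and $s'+\frac12$ are critical for $g_i$, and $L(s+\frac12,g_i)\sim\pi^{s-s'}L(s'+\frac12,g_i)$ by Shimura's theorem. The Euler factors at primes in $S$ take values in $\Qb^\times$ at these points. Therefore
\[
\frac{L^S(s+\frac12,\Sg)}{(2\pi i)^{d(s-s')}L^S(s'+\frac12,\Sg)}\sim\frac{L(j,\Sym^nf)}{(2\pi i)^{r(j-j')}L(j',\Sym^nf)}\sim\frac{L(j,\Sym^nf)}{(2\pi i)^{rj}c^\pm(\Sym^nf)} .
\]
A Tate twist does not change $\reg$, which was defined using de Rham generators. Theorem \ref{T:main} follows from Theorem \ref{T:general}.

On the middle term $X$ of $\xi$, the filtration $\overline F$ is the image of $F$ under the Frobenius at infinity. In a de Rham basis, this involution has entries in the field generated over $\Qb$ by the periods of $X$. Hence $\reg(\xi)/\delta$ lies in that field. Corollary \ref{C:periods} follows from (\ref{E:B}) and the functional equation.\qed

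\section{Regulators of Eisenstein classes}\label{S:regulator}

\subsection{The ambient group}\label{SS:ambient}

Fix $v\in V$ with $(v,v)=-c<0$ such that $V_0=v^\perp$ is isotropic. Let $H=\SO(V_0)$, of signature $(m,1)$. Let $H_0$ be the special orthogonal group of the anisotropic kernel of $V_0$, which is positive definite of dimension $2d-2$. Put
\[
V'=V\oplus\Q e,\qquad(e,e)=c,\qquad G'=\SO(V').
\]
We mark the objects attached to $G'$ with a prime. Let $\ell=e+v$ and $\ell^*=(e-v)/2c$. The stabilizer of $\Q\ell$ is a parabolic subgroup $P'=(\GL_1\times H)N'$. The group $G$ has two orbits on the isotropic lines of $V'$. The closed orbit consists of the lines in $V$. The open orbit contains $\Q\ell$, whose stabilizer is $H$.

The map $z\mapsto\ell^*+z-\frac12(z,z)\ell$ identifies $Y=V_0\otimes\C$ with an open subset of $\check D'$, on which $N'$ acts by translations and $\GL_1$ by dilations. The domain $D'$ consists of the points $z=x+iy$ with $y$ in one component of the negative cone. We have
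\[
Z:=Y\cap\check D=\{z\mid(z,z)=1/c\},\qquad D=Z\cap D'.
\]
Choose orthogonal vectors $y_0,x_0\in V_0\otimes\R$ of norms $-1/c$ and $1/c$. The points
\[
z_\tau=\sqrt{1-\tau^2}\,x_0+i\tau y_0\qquad(0<\tau\leq1)
\]
represent the orbits of $H^+$ on $D$. They lie on the orbit of $z_1$ under the split torus $\{a_t\}$ of the plane spanned by $v$ and $x_0$, with $\tau=1/\cosh t$. As $\tau\to0$, the invariant measure on $H^+\backslash G^+$ has radial part comparable to $\tau^{-m}d\tau/\tau$.

Put $a_i=b_i+\frac32$ for $1\leq i<d$. Fix a representation $W$ of $H$ with infinitesimal character $(a_1,\dots,a_{d-1},\pm1)$. For an integer $s$ with $3\leq s<b_{d-1}$, let $E_s$ be the representation of $G'$ with infinitesimal character $(a_1,\dots,a_{d-1},s,\pm1)$, and let $\cB_s^\bullet$ be its dual BGG complex. We choose the last sign so that $\cB_s^{d+1}$ has fiber $W$. The highest weight of $E_s$ is regular. The filtration degrees of $\cB_s^i$ are as follows:
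\[
\begin{array}{c|ccccc}
i&i\leq d-2&d-1&d&d+1&d+2\\\hline
\text{degree}&d-a_{i+1}&d-s&d-1,\ d+1&d+s&d+a_{d-1}
\end{array}
\]
If $s>b_d$, the branching law gives a $G$-map $E_s\to E_b$. Together with restriction of forms, it defines a filtered map $\res$ of de Rham complexes.

\subsection{Algebraic differential forms}

The translation invariant sections of $\cB_s^{d+1}$ on $Y$ give an $H$-map $e_s:W\to\Gamma(Y,\cB_s^{d+1})$ defined over $\Qb$. We have $de_s=0$, since the invariant sections of $\cB_s^{d+2}$ have a different weight under dilations. Put $A_s=\iota(e_s)$. This is an $H$-map from $W$ to closed polynomial $(d+1)$-forms in $F^{d+s}$, and it induces an isomorphism $W\simeq H^{d+1}(\mathfrak n',E_s)$.

The quadric $Z$ is a homogeneous space for $H$ with stabilizer $\SO(m)$, and $U$ occurs once in $W$. By Frobenius reciprocity,
\[
\mathcal T=\Hom_H(W,\Gamma(Z,\cB^d))
\]
is a line. We regard it as a line over $\Qb$.

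\begin{lemma}\label{L:algebra}
\leavevmode
\begin{itemize}
\item[(1)] Let $b_d<s<b_{d-1}$. There is an $H$-map $B_s$ over $\Qb$ from $W$ to polynomial $d$-forms in $F^{d-1}$ with $dB_s=A_s$. The element $t_s=\pr(\res B_s)$ of $\mathcal T$ is non-zero.
\item[(2)] Let $s\in\{b_d-\frac12,b_d-\frac32\}$. There is a $G$-equivariant differential operator $\cD$ over $\Qb$, of order $b_d-\frac12-s$, from sections of $\cB_s^{d+1}$ near $\check D$ to sections of $\cB^d$, such that the element $t_s=\cD e_s$ of $\mathcal T$ is non-zero.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $z\in Z(\Qb)$. Let $M_i$ and $M_i'$ be the spaces of linear forms on the jets at $z$ of sections of $\cB^i$ and $\cB^i_s$. They are generalized Verma modules for $\mathfrak g$ and $\mathfrak g'$, except that $M'_d$ is a sum of two. Equivariant differential operators correspond to $\mathfrak g$-maps in the opposite direction. The Hodge cocharacter at $z$ grades these modules so that the generators lie in the filtration degree of the bundle. Let $\mathfrak u\subset\mathfrak g$ be the abelian subalgebra that raises degrees by one.

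Filter $M'_i$ by the order of differentiation transversal to $\check D$. The quotients are sums of generalized Verma modules for $\mathfrak g$. Their generators are copies of the dual fiber, with degrees raised by $0,1,2,\dots$. Let $M'_{i,b}$ be the direct summand with generalized infinitesimal character $b$ under $\mathfrak g$. It is filtered by modules $M_j$, and it is a graded free module over $\Sym(\mathfrak u)$.

We first prove the following claim: the operator attached to a non-zero $\mathfrak g$-map $\psi:M_j\to M'_{d+1}$, with $j\in\{d,d+1\}$, does not kill $e_s$. Suppose it does. Then $\psi(M_j)$ annihilates $U(\mathfrak g)e_s(W)$. We have $\mathfrak g'=\mathfrak g+{\rm Lie}(P')$, and $e_s(W)$ is stable under ${\rm Lie}(P')$. So $\psi(M_j)$ annihilates $U(\mathfrak g')e_s(W)$, and hence lies in a proper $\mathfrak g'$-submodule of $M'_{d+1}$. The composition factors of such a submodule are the simple quotients of modules $M'_i$ with $i\geq d+2$. It therefore lies in degrees at least $d+a_{d-1}$. But $M_j$ is generated in degree $p_j<d+a_{d-1}$, a contradiction.

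For (2), we have $p_{d-1}<d+s\leq p_d$. So $M'_{d+1,b}$ lies in degrees at least $p_d$. Its part of degree $p_d$ contains $U^\vee$, because $U$ occurs in $W$. These vectors of lowest degree define a non-zero map $M_d\to M'_{d+1}$. It gives an operator of order $p_d-d-s$, and the claim applies.

For (1), the complex $\Gamma(Y,\cB_s^\bullet)$ is a summand of the polynomial de Rham complex, so it is exact in positive degrees. As $H$ is reductive, $e_s$ has an $H$-equivariant primitive. Let $B_s$ be its image under $\iota$. It lies in $F^{d-1}$ by the table above. The map of complexes $\varphi=\pr\circ\res\circ\,\iota$ satisfies $dt_s=\varphi(e_s)$. By the claim, it suffices to show that the dual map $\varphi_{d+1}:M_{d+1}\to M'_{d+1}$ is non-zero.

We have $\varphi_0\neq0$, since $\varphi$ induces $E_s\to E_b$ on horizontal sections. Suppose $\varphi_i\neq0$ for some $i\leq d$. By the table, all degrees of $M'_i$ exceed $p_{i-1}$ when $i\geq1$. Hence $M'_{i,b}$ lies in degrees at least $p_i$. Thus $\varphi_i$ sends a basis of the generators of $M_i$ to part of a $\Sym(\mathfrak u)$-basis of $M'_{i,b}$, and so $\varphi_i$ is injective. The differential $M_{i+1}\to M_i$ is non-zero, so $\varphi_{i+1}\neq0$. The assertion follows by induction.
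\end{proof}

For a polynomial form $C$ on $Y$, let $\check C$ be its pullback under $z\mapsto\overline z$. If $C\in F^q$, then $\check C\in\overline F{}^q$ on $D'$. Let $\sk(C)$ be the integral over $-1\leq t\leq1$ of the pullback of $C$ under $(t,x+iy)\mapsto x+ity$. The operator $\sk$ commutes with $P'(\R)$, and
\begin{equation}\label{E:k}
d\sk(C)+\sk(dC)=C-\check C .
\end{equation}

We measure forms by the Hodge metric. If $C\in F^q$, then
\begin{equation}\label{E:size}
C,\ \check C,\text{ and }\sk(C)\text{ have norm }O(\tau^q)\text{ at }z_\tau .
\end{equation}
Indeed, $F^q$ is spanned over polynomial functions by translation invariant forms that are homogeneous of degrees $q'\geq q$. By invariance and homogeneity, such a form and its pullbacks have norm $O(\tau^{q'})$ at $x+i\tau y_0$. The polynomial coefficients stay bounded. The same bound holds for algebraic $E_b$-valued forms in $F^q$ on $Z$, since they are restrictions of such forms $C$.

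\subsection{Eisenstein classes}\label{SS:Eis}

Let $\rho$ be an automorphic representation of $H_0(\A)$ with infinitesimal character $(a_1,\dots,a_{d-2},\pm a_{d-1})$, and let $\chi$ be a Dirichlet character. Put
\[
\sigma=\Ind(\chi|\cdot|\boxtimes\rho)\ \text{ on }H(\A),\qquad I_s=\Ind(|\cdot|^s\boxtimes\sigma)\ \text{ on }G'(\A).
\]
Since $1<a_{d-1}$, the principal series $\sigma_\infty$ is irreducible under $H^+$ by \cite{SV}. It has relative Lie algebra cohomology in degrees $d-1$ and $d$ for one of the two choices of $W$ \cite[III.3.3]{BW}, and we make that choice. We consider the integers $3\leq s<b_{d-1}$ with
\begin{equation}\label{E:parity}
\chi(-1)=(-1)^s .
\end{equation}
By comparing highest weights, one sees that this is the condition for $-1\in G'(\R)$ to act trivially on $I_{s,\infty}\otimes E_s$.

We use weak transfer in the following form \cite{CZ}, \cite{Shin}. A discrete automorphic representation of an even special orthogonal group has the standard Satake parameters and the infinitesimal character of an isobaric sum of unitary discrete representations of general linear groups. No two of the numbers $\pm a_i,\pm s,\pm1$ differ by $1$. So for the representations of $G'$, $H$, and $H_0$ that occur below, all the summands are cuspidal.

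Let $\mathfrak H$ be the hyperbolic space of $H^+$, and let $Y_H=H(\Q)^+\backslash\mathfrak H\times H(\A_f)$. Let
\[
\cH\subset H^{d-1}(Y_H,W),\qquad\cN_s\subset\varinjlim_{K'} H^{2d}(\Sh'_{K'},E_s)
\]
be the generalized Hecke eigenspaces with the standard Satake parameters of $\sigma$ and of $I_s$ at almost all primes. They are defined over $\Qb$. Let $I_s(\cH)$ be the representation of $G'(\A_f)$ induced from $|\cdot|^s\boxtimes\cH$. We pull back forms on $\mathfrak H$ to $D'$ by $x+iy\mapsto\R_+y$. The symbol $\wedge$ will include the contraction of $W$ with $W^\vee$.

\begin{prop}\label{P:Eis}
\leavevmode
\begin{itemize}
\item[(1)] The Eisenstein series attached to $\sigma$ and $I_s$ are holomorphic at the points in question. Every class in $\cH$ is represented by a unique Eisenstein form, and we identify the two.
\item[(2)] The map $u\mapsto[\Eis(A_s\wedge u)]$ is an isomorphism $I_s(\cH)\to\cN_s$ which respects the Betti $\Qb$-structures.
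\item[(3)] At each level, the motive $\cN_s$ is a sum of copies of $\Qb(-d-s)$.
\end{itemize}
\end{prop}

\begin{proof}
The intertwining operators in the constant terms are products of operators of rank one. Those for $\GL_2$ are evaluated at $s\pm1\geq2$, where they converge. Those for $H$ are evaluated at $s$ or at $1$. A pole there would force the inducing datum to be fixed by the non-trivial Weyl element \cite[IV.3.12]{MW}. This is impossible, since that element changes the sign of $a_{d-1}$ in $\rho_\infty$. Hence the series are holomorphic.

The coefficients have regular highest weight. By \cite[Theorem 19]{Fra}, the cohomology is then a direct sum of modules induced from the cuspidal cohomology of Levi subgroups, with coefficients in the Kostant components of dominant exponent. The transfer of $I_s$ has exactly four non-unitary cuspidal summands, and they are characters. By weak transfer and the theorem of Jacquet and Shalika, only the cuspidal supports $(|\cdot|^s,\chi|\cdot|,\rho')$ contribute to $\cN_s$, where $\rho'$ has the same transfer as $\rho$. There is one Kostant component of exponent $(s,1)$, and it has degree $2d$. In the same way $\cH$ comes from the supports $(\chi|\cdot|,\rho')$. The corresponding Eisenstein forms are independent in cohomology because of their constant terms. This proves (1), and it shows that $I_s(\cH)$ and $\cN_s$ have the same dimension at each level.

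The cohomology in degree $2d$ of the links of the zero-dimensional Baily--Borel cusps is a sum of modules induced from
\[
H^{2d-i}(Y_H,H^i(\mathfrak n',E_s)).
\]
The restriction of $\Eis(A_s\wedge u)$ to the links is given by its constant term along $P'$. Its component with $i=d+1$ is $u$. The other terms have exponents $\pm1$ and $-s$, so they contribute only to $i\leq d$. Thus the map in (2) is injective, hence bijective, and its inverse is defined over $\Qb$.

By \cite{BuW}, a Kostant component of filtration degree $q$ contributes Hodge type $(q,q)$ to the cohomology of the links. So the motive $\cN_s$ embeds in the graded piece of weight $2(d+s)$ of this cohomology. The Kuga--Satake abelian scheme degenerates totally at these cusps. In a smooth toroidal compactification of one of its powers, the fiber over such a cusp is therefore a union of torus strata \cite{P1}. It follows that the cohomology of the links is a successive extension of Artin--Tate motives. Hence $\cN_s(d+s)$ is an Artin motive. By \cite{P2}, the Galois group acts on it through class field theory and the subgroup $\widehat\Z^\times\subset\GL_1(\A_f)$ of the Levi subgroup. This subgroup acts trivially, because the inducing character is $|\cdot|^s$. This proves (3).
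\end{proof}

\begin{lemma}\label{L:sigma}
If $s$ and $s'$ lie in $[3,b_{d-1})$ and satisfy (\ref{E:parity}), then $L^S(s+1,\sigma)\sim\pi^{(d+1)(s-s')}L^S(s'+1,\sigma)$.
\end{lemma}

\begin{proof}
We have $L^S(s+1,\sigma)=L^S(s+2,\chi)L^S(s,\chi^{-1})L^S(s+1,\rho)$, and the Euler products converge absolutely. By (\ref{E:parity}), the two Dirichlet factors are critical and contribute $\pi^{2(s-s')}$. Let $\rho_1$ be a cuspidal summand of the transfer of $\rho$. It has even degree $2k$, and $\rho_1\otimes|\det|^{1/2}$ is cohomological. The integers $4\leq z\leq a_{d-1}$ are critical for it. By Harder and Raghuram \cite[Theorem 7.21]{HR}, applied to two consecutive ratios so that the relative periods cancel, the completed values at $z$ and $z+2$ have algebraic ratio. Hence $L^S(z+2,\rho_1)\sim\pi^{2k}L^S(z,\rho_1)$. The numbers $k$ add up to $d-1$.
\end{proof}

\subsection{Comparison of periods}\label{SS:periods}

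Fix $\eta\in\cH$ and a test form $\omega$. We consider $H(\Q)^+$-invariant $E_b$-valued forms $\Theta$ on $D\times H(\A_f)$. We say that $\Theta$ has \emph{order} $q$ if its components at $hz_\tau$, in an orthonormal frame transported by $ha_t$, are finite sums $\sum c_i(\tau)\psi_i(h)$ with $c_i(\tau)=O(\tau^q)$. Here the $\psi_i$ are $K$-finite automorphic forms on $H(\A)$. For $\Theta$ of degree $m$, put
\[
J(\Theta)=\int_{H(\Q)^+\backslash D\times H(\A_f)}\Theta\wedge\omega ,
\]
where we integrate first over the orbits of $H$ and then over $\tau$.

\begin{lemma}\label{L:Stokes}
The integral $J(\Theta)$ converges if $\Theta$ has order $d-1$. If $\Theta_1$ has degree $m-1$ and order $d-1$, then $J(d\Theta_1)=0$.
\end{lemma}

\begin{proof}
The inner integrals are values of the continuous $H(\R)$-invariant pairing
\begin{equation}\label{E:P}
P(\phi,\psi)=\int_{H(\Q)\backslash H(\A)}\phi(h)\psi(h)\,dh .
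\end{equation}
We show that any such pairing satisfies
\begin{equation}\label{E:decay}
P(a_t\phi,\psi)=O(e^{-(m/2+b_d-\epsilon)t})\qquad(t\to\infty)
\end{equation}
for $K$-finite $\phi$ and $\psi$. Write $a_t=\exp(-tX_0)$, with $X_0$ and $\mathfrak n$ as in Lemma \ref{L:exponents}. The reflection in $v$ induces an involution $\vartheta$ of $\mathfrak g$ which fixes $\mathfrak h$ and sends $X_0$ to $-X_0$. For $X\in\mathfrak n$ we have $X+\vartheta X\in\mathfrak h$, and therefore
\[
P(a_tX\phi,\psi)=-e^{-t}P(a_t\phi,(X+\vartheta X)\psi)-e^{-2t}P(a_t(\vartheta X)\phi,\psi).
\]
By continuity, all the functions $P(a_t\phi,\psi)$ are $O(e^{-\nu t})$ for some real $\nu$. Let $Q$ be the polynomial of Lemma \ref{L:exponents}-(1). The displayed identity shows that $Q(-d/dt)P(a_t\phi,\psi)=O(e^{-(\nu+1)t})$. Solving this equation, we may replace $\nu$ by any number less than $\min(\nu+1,\frac m2+b_d)$. Iteration gives (\ref{E:decay}).

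Consequently the radial integrand of $J(\Theta)$ is $O(\tau^{b_d-1/2-\epsilon})\,d\tau/\tau$. For the second assertion, apply Stokes' theorem to the region $\tau\geq\tau_0$, on which $\omega$ is rapidly decreasing. The boundary term is $O(\tau_0^{b_d-1/2-\epsilon})$, and it tends to zero.
\end{proof}

For $t\in\mathcal T$, put $J(t)=J(\iota(t)\wedge\eta)$. By (\ref{E:type}), only the part $t\wedge\eta^{0,d-1}$ contributes.

\begin{prop}\label{P:compare}
\leavevmode
\begin{itemize}
\item[(1)] If $b_d<s<b_{d-1}$, then $J(\res\sk(A_s)\wedge\eta)=J(t_s)$.
\item[(2)] If $s\in\{b_d-\frac12,b_d-\frac32\}$, then $J(\cD(e_s\wedge\eta^{0,d-1}))=J(t_s)$.
\end{itemize}
\end{prop}

\begin{proof}
By (\ref{E:k}) and (\ref{E:homotopy}),
\[
\res\sk(A_s)=\iota(t_s)+h(\res A_s)-\res\check B_s+d\bigl(h(\res B_s)-\res\sk(B_s)\bigr).
\]
The second term lies in $F^{d+s}$, and the third in $\overline F{}^{\,d-1}$. We have $d+s>p_d$ and $d-1>p_{d-1}$, so neither contributes, by (\ref{E:type}). The last term does not contribute, by (\ref{E:size}) and Lemma \ref{L:Stokes}, since $\eta$ is closed. This proves (1).

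Assertion (2) is clear if $\cD$ has order zero. If it has order one, its symbol applied to $e_s$ is an equivariant algebraic section $X$ of $W^\vee\otimes TY|_Z\otimes\cB^d$. Since $\eta$ is closed, $\partial\eta^{0,d-1}=-\overline\partial\eta^{1,d-2}$. Hence
\[
\cD(e_s\wedge\eta^{0,d-1})=t_s\wedge\eta^{0,d-1}+\overline\partial(X\lrcorner\,\eta^{1,d-2}).
\]
Using the Hodge splitting, regard $X\lrcorner\,\eta^{1,d-2}$ as an $(m-1)$-form in $F^{p_d}$. It has order $p_d-1\geq d-1$, and $d$ agrees on it with $\pm\overline\partial$ modulo $F^{p_d+1}$. We conclude by (\ref{E:type}) and Lemma \ref{L:Stokes}.
\end{proof}

\subsection{The global zeta integral}

Assume now that $\eta$ is $\Qb$-rational. Let $S$ contain $2$, $\infty$, and all primes at which any of our data is ramified or $\Sg_p$ is not tempered. Let $K=\prod K_p$ be hyperspecial outside $S$, and so small at $S$ that $K\cap H(\A_f)$ fixes $\eta$. Let $u_s\in I_s(\cH)$ be the $K$-invariant section with $u_s(1)=\eta$ that is spherical outside $S$ and supported on the open set $P'(\Q_p)K_p$ at each prime $p\in S$. It is $\Qb$-rational. Put
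\[
\Lambda(s)=\frac{L^S(s+\frac12,\Sg)}{L^S(s+1,\sigma)} .
\]
This is a non-zero, absolutely convergent Euler product.

\begin{lemma}\label{L:unfold}
Let $s$ and $s'$ be as in Theorem \ref{T:general}, and assume (\ref{E:parity}). There is a constant $c_0\neq0$ such that, for all test forms $\omega$ of level $K$,
\[
\bigl\<\res\Eis(\sk(A_s)\wedge u_s),\omega\bigr\>=c_0\Lambda(s)J(t_s),\qquad
\bigl\<\cD\Eis(e_{s'}\wedge u_{s'}^{0,d-1}),\omega\bigr\>=c_0\Lambda(s')J(t_{s'}).
\]
\end{lemma}

\begin{proof}
The form $\sk(A_s)$ transforms under $P'(\R)$ as $A_s$ does. The operator $\cD$ acts by right differentiation followed by restriction to $G$. So each left side is a sum of integrals over $G(\Q)\backslash G(\A)$ of a cusp form $\phi$ against an Eisenstein series on $G'$. Put the inducing section in a holomorphic family $\Phi_z$, and unfold for ${\rm Re}(z)$ large. The closed orbit contributes zero by cuspidality. The open orbit gives
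\[
\int_{H(\A)\backslash G(\A)}P(g\phi,\Phi_z(g))\,dg .
\]
At $p\notin S$, integration over $H(\Q_p)\backslash G(\Q_p)$ multiplies any invariant pairing of spherical Hecke eigenvectors by $L(z+\frac12,\Sg_p)/L(z+1,\sigma_p)$. This is the unramified computation of \cite{MS}; see also \cite{GPSR}. At a prime $p\in S$ we get the volume of the image of $K_p$, which is independent of $z$.

The Euler product converges for ${\rm Re}(z)\geq3$. So does the remaining archimedean integral, by (\ref{E:decay}). We may therefore put $z=s$ or $z=s'$. The archimedean integrals are then the left sides in Proposition \ref{P:compare}, and $c_0$ depends only on $K$ and the measures.
\end{proof}

\subsection{The extension and its regulator}

\begin{prop}\label{P:reg}
Under the assumptions of Lemma \ref{L:unfold}, put $M=M(\Sg_f)\otimes\Sg_f^K$. There exist $\xi\in\Ext^1(\Qb(-d-s),M)$ and $\delta\in\gr_F^{p_d}M_{\rm dR}$ such that, for all test forms $\omega$ of level $K$,
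\[
\<\reg(\xi),\omega\>=(2\pi i)^{d+s}c_0\Lambda(s)J(t_s),\qquad\<\delta,\omega\>=(2\pi i)^{d+s'}c_0\Lambda(s')J(t_{s'}).
\]
\end{prop}

\begin{proof}
Choose a neat level $K'\supset K$ fixing $u_s$ and $u_{s'}$, and put $R=T\circ\res$. Let $\mathcal C$ be the fiber of the map
\[
R:R\Gamma(\Sh'_{K'},E_s)\longrightarrow R\Gamma(\Sh_K,E_b).
\]
The cohomology of $E_s$ vanishes below the middle degree $m+1$ by \cite{LS}, and $T$ kills $H^{m+1}(\Sh_K,E_b)$. So we have an exact sequence of motives
\[
0\longrightarrow H^m(\Sh_K,E_b)\longrightarrow H^{m+1}(\mathcal C)\longrightarrow H^{m+1}(\Sh'_{K'},E_s)\longrightarrow0 .
\]
Put
\[
\alpha=\Eis(A_s\wedge u_s),\qquad\check\alpha=\Eis(\check A_s\wedge u_s),\qquad\gamma=\Eis(\sk(A_s)\wedge u_s).
\]
By Proposition \ref{P:Eis}, $(2\pi i)^{d+s}[\alpha]$ is the image of the de Rham generator under a morphism from $\Qb(-d-s)$. We pull back the sequence by this morphism and push it out to $M$. This defines $\xi$.

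The complex $\mathcal C$ is computed by pairs of forms, with $d(x,y)=(dx,Rx-dy)$. The forms $R\alpha\in F^{d+s}$ and $R\check\alpha\in\overline F{}^{\,d+s}$ are exact. By strictness, they have primitives $\gamma_1\in F^{d+s}$ and $\gamma_2\in\overline F{}^{\,d+s}$. Then $(\alpha,\gamma_1)$ and $(\check\alpha,\gamma_2)$ are lifts of $[\alpha]$ in the two Hodge filtrations. By (\ref{E:k}) we have $\alpha-\check\alpha=d\gamma$, so their difference is cohomologous to $(0,\gamma_1-\gamma_2-R\gamma)$. By (\ref{E:type}),
\[
\<\reg(\xi),\omega\>=-(2\pi i)^{d+s}\<R\gamma,\omega\>=-(2\pi i)^{d+s}\<\res\gamma,\omega\> .
\]
After changing the sign of $\xi$, the first formula follows from Lemma \ref{L:unfold}.

By Proposition \ref{P:Eis} again, $(2\pi i)^{d+s'}[\Eis(A_{s'}\wedge u_{s'})]$ is a $\Qb$-rational de Rham class. Its image in
\[
\gr_F^{d+s'}H^{2d}(\Sh'_{K'},E_{s'})=H^{d-1}((\cB_{s'}^{d+1})^{\rm can})
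\]
is represented by $(2\pi i)^{d+s'}\Eis(e_{s'}\wedge u_{s'}^{0,d-1})$. The operator $\cD$ is the composite of a jet map, restriction to $\check D$, and a map of homogeneous bundles. Each of these induces a $\Qb$-rational map of canonical extensions on compatible toroidal compactifications \cite{H1}. Applying $\cD$ and then $T$, we obtain a class $\delta\in\gr_F^{p_d}M_{\rm dR}$. The second formula follows from Lemma \ref{L:unfold}.
\end{proof}

\section{Non-vanishing of periods}\label{S:nonvanishing}

It remains to choose $v$, $\rho$, and $\eta$ so that $J$ does not vanish on $\mathcal T$.

\subsection{The archimedean integral}

This subsection is local, and $v$ may be any real negative vector. Put $s_0=b_d-\frac12$, so that the operator $\cD$ for $s_0$ has order zero. Let $I$ be the representation of $(G')^+$ induced from $|\cdot|^{s_0}\boxtimes\sigma_\infty|_{H^+}$, with the central character of $E_{s_0}$. It has the infinitesimal character of $E_{s_0}^\vee$. The form $e_{s_0}\wedge\eta^{0,d-1}$ corresponds to an invariant vector in $I\otimes\bigwedge^{d-1}\C^{2d}\otimes W$, for the appropriate action of $\SO(2d)\times\SO(2)$.

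Let $\Sg'$ be the discrete series representation of $(G')^+$ that contributes to $H^{d-1}(\cB_{s_0}^{d+1})$. Its Harish-Chandra parameter has entries $(a_1,\dots,a_{d-1},\pm1)$ on $\SO(2d)$ and $\pm s_0$ on $\SO(2)$. Its lowest $K$-type $\mu'$ is dual to the Cartan component of $\bigwedge^{d-1}\C^{2d}\otimes W$.

\begin{lemma}\label{L:embedding}
The type $\mu'$ occurs once in $I$. It is spanned by the components of $e_{s_0}\wedge\eta^{0,d-1}$, and it generates a subrepresentation isomorphic to $\Sg'$.
\end{lemma}

\begin{proof}
Let $(w_1,\dots,w_d)$ be the highest weight of $W$. The highest weight of $\rho_\infty$ is $(w_1+1,\dots,w_{d-1}+1)$, up to the sign of the last entry. So the $\SO(m)$-types $\lambda$ of $\sigma_\infty$ have multiplicity one and satisfy $\lambda_i\geq w_i+1$ for all $i<d$. The Cartan component is the only constituent of $\bigwedge^{d-1}\C^{2d}\otimes W$ that contains such a type, and it contains exactly one. The first two assertions follow by Frobenius reciprocity.

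The positive system of $\Sg'$ has two strongly orthogonal non-compact simple roots on which the parameter takes the values $s_0+1$ and $s_0-1$. They form a fundamental sequence in the sense of Knapp and Wallach. By \cite{KW}, $\Sg'$ embeds in the principal series whose parameter is obtained by Cayley transform in these roots. That principal series has exponent $(s_0,\pm1)$, and its $\SO(2d-2)$-type has infinitesimal character $(a_1,\dots,\pm a_{d-1})$. Induce in stages through $H$. The intermediate representation is irreducible, and so its isomorphism class is unchanged by the Weyl group. Its infinitesimal character then shows that it is $\sigma_\infty$. Thus $\Sg'$ embeds in $I$.
\end{proof}

Restriction of forms and the operator $\cD$ give an $\SO(m)$-map
\[
\textstyle\bigwedge^{d-1}\C^{2d}\otimes W\longrightarrow\bigwedge^{d-1}\C^m\otimes U .
\]
The induced map between Cartan components is non-zero. Indeed, under the Borel--Weil theorem it is the product of two non-zero sections of line bundles on the product of the flag varieties of $\SO(2d)$ and $\SO(m)$.

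Let $(\phi_i)$ be an orthonormal basis of the lowest $K$-type $\mu$ of $\Sg_b^+$. Let $(\Phi_i)$ be the dual basis of the copy of $\mu^\vee$ in $\mu'\subset I$. For a continuous $H^+$-invariant bilinear form $P$ on $\Sg_b^+\times\sigma_\infty$, put
\[
\mathcal J(P)=\int_{H^+\backslash G^+}\sum_iP(g\phi_i,\Phi_i(g))\,dg .
\]
This converges by (\ref{E:decay}). Suppose that $\omega$ and $\eta$ come from finite vectors of $\Sg$ and $\sigma$, and that $P$ is the period (\ref{E:P}) with these finite vectors fixed. By the above, $J(t_{s_0})$ is then a non-zero multiple of $\mathcal J(P)$.

\begin{prop}\label{P:arch}
\leavevmode
\begin{itemize}
\item[(1)] The integral over $H^+$ of the product of a matrix coefficient of $\Sg_b^+$ and a matrix coefficient of $\sigma_\infty$ is not identically zero.
\item[(2)] If $P\neq0$, then $\mathcal J(P)\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
For smooth vectors $\Phi^\vee\in I^\vee$ and $\phi^\vee\in(\Sg_b^+)^\vee$, put
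\[
\Xi(\Phi^\vee,\phi^\vee)=\int_{G^+}\sum_i\<g\Phi_i,\Phi^\vee\>\<g\phi_i,\phi^\vee\>\,dg .
\]
By Lemma \ref{L:embedding}, both factors are matrix coefficients of discrete series. So the integral converges \cite[Proposition 1.1]{II} and defines a continuous $G^+$-invariant form. By a theorem of Sun \cite{Sun}, the compression of a discrete series to its lowest $K$-type is positive definite on $\exp\mathfrak p$, where $\mathfrak p$ is the non-compact part of the real Cartan decomposition. The sum of the values of $\Xi$ on the vectors dual to $(\Phi_j,\phi_j)$ is thus the integral of the trace of a product of two positive definite matrices. Hence $\Xi\neq0$.

We claim that $\Xi$ is non-zero on some $\Phi^\vee$ with compact support in the open orbit $H^+\backslash G^+$. Suppose not. Then $\Xi$ is supported on the closed orbit, which is a hypersurface, and it has a finite transversal order $k\geq0$. Its leading term is a non-zero invariant pairing of $(\Sg_b^+)^\vee$ with a representation induced from the stabilizer in $G^+$ of an isotropic line. In unnormalized terms, $\mathfrak n$ acts trivially on the inducing representation and $X_0$ acts by $d-s_0+k$. By Frobenius reciprocity, $X_0$ has the eigenvalue
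\[
m-(d-s_0+k)=\tfrac m2+b_d-1-k
\]
on the $\mathfrak n$-coinvariants of $(\Sg_b^+)^\vee$. This contradicts Lemma \ref{L:exponents}-(1).

Take such a $\Phi^\vee$ and a $K$-finite $\phi^\vee$ with $\Xi(\Phi^\vee,\phi^\vee)\neq0$. Write the pairing of $I$ with $I^\vee$ as an integral over the open orbit. Changing the order of integration gives
\[
\Xi(\Phi^\vee,\phi^\vee)=\int_{H^+\backslash G^+}\mathcal J(P_x)\,dx,\qquad
P_x(\phi,\psi)=\int_{H^+}\<h\phi,x\phi^\vee\>\<h\psi,\Phi^\vee(x)\>\,dh .
\]
We check absolute convergence. The variable $x$ stays in a compact set. If $h$ has Cartan coordinate $t'$, then $\Delta(ha_t)=\cosh t'\cosh t$. The matrix coefficients of $\sigma_\infty$ are bounded by a spherical function of size $e^{(2-d)t'}$, and the Haar measure of $H^+$ grows like $e^{(2d-2)t'}$. Also $\Phi_i(a_t)=O(e^{-(d+s_0)t})$. By Lemma \ref{L:exponents}-(2), the integrand including the measures is $O(e^{-t'/4}e^{-s_0t})$, as required.

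So $\mathcal J(P_x)\neq0$ for some $x$, which proves (1). The space of continuous $H(\R)$-invariant forms on $\Sg_b\times\sigma_\infty$ has dimension at most one \cite{SZ}. We have $H(\R)=\{\pm1\}\times H^+$, and $-1$ exchanges the two summands of $\Sg_b$. So this space is identified with the space of $H^+$-invariant forms on $\Sg_b^+\times\sigma_\infty$. Every non-zero $P$ is therefore a multiple of $P_x$, which proves (2).
\end{proof}

\subsection{Fourier coefficients}

Since $\dim V\geq5$, the space $V$ is isotropic. Fix a rational isotropic line. Its stabilizer is $(\GL_1\times\SO(V_1))N$, where $V_1$ has signature $(m-1,1)$ and $N\simeq V_1$. A vector $v\in V_1$ defines a character $\psi_v$ of $N(\Q)\backslash N(\A)$, and hence Fourier coefficients $\phi_v$ of $\phi\in\Sg$. If $v$ is negative, it satisfies the assumptions of \S\,\ref{SS:ambient}. Its stabilizer in $\SO(V_1)$ is $H_0$, and $N_H=N\cap H$ is its orthogonal complement in $N$.

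\begin{prop}\label{P:Bessel}
There exist a negative vector $v\in V_1$ and $\rho$ as in \S\,\ref{SS:Eis} such that the Bessel period
\[
\beta(\phi,\varphi)=\int_{H_0(\Q)\backslash H_0(\A)}\phi_v(h)\varphi(h)\,dh
\]
is non-zero on $\Sg\times\rho$.
\end{prop}

\begin{proof}
For a negative $y\in V_1\otimes\R$, let $\varepsilon_y$ be the idempotent measure on its compact stabilizer that projects onto the two types with infinitesimal characters $(a_1,\dots,\pm a_{d-1})$. Matrix coefficients of discrete series are integrable over $N(\R)$, so we may define
\[
\beta_y(\phi,\phi^\vee)=\int_{N(\R)}\<n\,\varepsilon_y\phi,\phi^\vee\>\overline{\psi_y(n)}\,dn .
\]

We first show that some $\beta_y$ is non-zero. Start from a non-zero integral in Proposition \ref{P:arch}-(1), for any negative $v\in V_1$. Write the matrix coefficient of $\sigma_\infty$ as an integral over the maximal compact subgroup, and use the Iwasawa decomposition of $H^+$. The resulting integral converges absolutely, by the bounds in the proof of that proposition. It follows that
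\[
\int_{N_H(\R)}\<n\,\varepsilon_v\phi,\phi^\vee\>\,dn\neq0
\]
for some $\phi$ and $\phi^\vee$. The integrals over the cosets of $N_H(\R)$ thus define a non-zero continuous integrable function on the line $N(\R)/N_H(\R)$. Its Fourier transform is $t\mapsto\beta_{tv}(\phi,\phi^\vee)$, which is therefore non-zero for some $t\neq0$.

Choose $F_1\in C_c^\infty(\SO(V_1)(\R))$ close to the delta function, and a smooth bump function $F_0$ on $V_1\otimes\R$ concentrated near $tv$. Define
\[
F(nl)=\int F_0(y)\,(\varepsilon_y*F_1)(l)\,\overline{\psi_y(n)}\,dy\qquad(n\in N(\R),\ l\in\SO(V_1)(\R)).
\]
This function is Schwartz in $n$ and compactly supported in $l$. We have
\[
\<F\phi,\phi^\vee\>=\int F_0(y)\beta_y(F_1\phi,\phi^\vee)\,dy\neq0 .
\]
So $F\phi\neq0$ for some cusp form $\phi\in\Sg$. As $G(\Q)$ is dense in $G(\R)$, we have $(F\phi)(g)\neq0$ for some $g\in G(\A_f)$. The Fourier expansion along $N$ gives
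\[
(F\phi)(g)=\sum_{v\in V_1}F_0(v)\,(\varepsilon_vF_1\phi)_v(g).
\]
Take $v$ for which the term is non-zero, and decompose $h\mapsto(F_1\phi)_v(hg)$ on the compact quotient $H_0(\Q)\backslash H_0(\A)$. This gives $\rho$.
\end{proof}

\begin{prop}\label{P:global}
Let $v$ and $\rho$ be as in Proposition \ref{P:Bessel}. For every Dirichlet character $\chi$, the period (\ref{E:P}) is non-zero on $\Sg\times\sigma$.
\end{prop}

\begin{proof}
Let $\psi_z$ be a flat section of $\Ind(\chi|\cdot|^z\boxtimes\rho)$, and let $K_H$ be a maximal compact subgroup of $H(\A)$. The constant term of a cusp form $\phi$ along $N_H$ is $\sum_{t\in\Q^\times}\phi_{tv}$. So for ${\rm Re}(z)$ large,
\[
P(\phi,\Eis(\psi_z))=\int_{K_H}\int_{\A^\times}\beta(ak\phi,\psi(k))\,\chi(a)|a|^{z-d+1}\,d^\times a\,dk
=Z_S(z)\cdot\frac{L^S(z+\frac12,\Sg\otimes\chi)}{L^S(z+1,\rho\otimes\chi)} .
\]
Here $Z_S(z)$ is the integral over the places in $S$, and the second equality is the unramified computation of \cite{Sug}; see also \cite{GPSR}. Both Euler products converge absolutely for ${\rm Re}(z)\geq1$.

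Start with $\beta(\phi,\varphi)\neq0$. At each place in $S$, convolve $\phi$ with a Schwartz function on the line spanned by $v$ in $N$. This multiplies $a\mapsto\beta(a\phi,\varphi)$ by the Fourier transform of that function, which we take to be a bump function near $a=1$. The integral over $a$ at $k=1$ and $z=1$ is then non-zero. At the primes in $S$, take $\psi$ supported so near the identity coset that only this value of $k$ matters.

At infinity, the Bessel function decreases rapidly as $|a|\to\infty$. As $a\to0$ it is $O(|a|^{m/2})$ uniformly in $k$, by Lemma \ref{L:exponents}-(1) and the asymptotic expansions in \cite[\S\,15.2]{Wal}. So the inner integral converges for ${\rm Re}(z)\geq1$ and is continuous in $k$. Taking $\psi_\infty$ concentrated near the identity coset, with $\psi(1)=\varphi$, we get $Z_S(1)\neq0$. By continuity we may replace the archimedean vectors by $K$-finite ones.
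\end{proof}

\subsection{Proof of Theorem \ref{T:general}}

Choose $v$ and $\rho$ by Proposition \ref{P:Bessel}, and choose $\chi$ with $\chi(-1)=(-1)^s$. By Propositions \ref{P:global} and \ref{P:arch}-(2), we have $J(t_{s_0})\neq0$ for some $\eta\in\cH$ and some test form $\omega$. Since $\cH$ is spanned by $\Qb$-rational classes, we may take $\eta$ rational. Choose $K$ small enough to fix $\omega$.

By Lemma \ref{L:algebra}, the elements $t_s$, $t_{s'}$, and $t_{s_0}$ are non-zero vectors in the $\Qb$-line $\mathcal T$. Write $t_s=c_1t_{s'}$ with $c_1\in\Qb^\times$. The class $\delta$ of Proposition \ref{P:reg} is non-zero, since $J(t_{s'})\neq0$. Comparing the two formulas of that proposition for all test forms of level $K$, we obtain
\[
\reg(\xi)=c_1\,(2\pi i)^{s-s'}\,\frac{\Lambda(s)}{\Lambda(s')}\cdot\delta .
\]
By Lemma \ref{L:sigma},
\[
(2\pi i)^{s-s'}\,\frac{\Lambda(s)}{\Lambda(s')}\sim\frac{L^S(s+\frac12,\Sg)}{(2\pi i)^{d(s-s')}\,L^S(s'+\frac12,\Sg)} .
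\]
Finally, apply a $\Qb$-linear form on $\Sg_f^K$ that does not kill $\delta$, and rescale $\delta$. This proves Theorem \ref{T:general}, and with it Theorem \ref{T:main}.\qed

\end{document}
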